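\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\WW}{\mathbb W}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\NT}{\mathbf N}
\newcommand{\eps}{\varepsilon}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}

\begin{document}

\title[Quantitative Oppenheim, uniformly in the target]{Quantitative Oppenheim conjecture for quadratic forms of rank $4$, uniformly in the target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The values of an indefinite quadratic form $Q$ on a ball of radius $T$ spread over an interval of length about $T^2$. For irrational forms of rank at least $5$, the values at integral vectors are known to become dense on this scale. In rank $4$, square-root cancellation in the circle method is just insufficient.

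We settle the case of rank $4$. For every irrational indefinite form of rank $4$, the least integral solution of $|Q(x)-\xi|<\eps$ is asymptotically as small as the least real solution as $|\xi|\to\infty$. For Diophantine forms, the asymptotic formula of Eskin, Margulis and Mozes holds uniformly in the position of the interval.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{History}
Let $Q$ be a nondegenerate indefinite real quadratic form of rank $n\ge3$ which is irrational, that is, not a multiple of an integral form. Margulis \cite{Mar} proved Oppenheim's conjecture that $Q(\ZZ^n)$ is dense in $\RR$. The quantitative problem is to count the integral vectors of norm less than $T$ at which $Q$ lies in a fixed interval. Dani and Margulis \cite{DM} found the asymptotically exact lower bound, of order $T^{n-2}$. Eskin, Margulis and Mozes \cite{EMM} proved the asymptotic formula in all signatures other than $(2,1)$ and $(2,2)$, and for almost every form in these two. After removing exceptional subspaces, it holds for all Diophantine forms (\cite{EMM2}, \cite{Kim}; see also \cite{KO}). The $S$-arithmetic theory is due to Borel and Prasad \cite{BP}, to Han, Lim and Mallahi-Karai \cite{HLM}, and, for generic forms of rank $3$ and $4$, to Han \cite{Han}.

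These theorems describe a bounded part of a set of values whose diameter is about $T^2$. One would like to move the interval to any target $\xi$ in this range, and so to solve $|Q(x)-\xi|<\eps$ with $\|x\|\ll|\xi|^{1/2}$. The proofs above use the orthogonal group of $Q$ and keep $\xi$ fixed. Effective equidistribution lets $\xi$ grow like a small power of $T$; see \cite{LMWY} for rank $3$, and \cite{Lin} for the equidistribution theorem in rank $4$.

Targets of order $T^2$ have been reached by the circle method. Bentkus and G\"otze \cite{BG} did this for $n\ge9$, and Buterus, G\"otze, Hille and Margulis \cite{BGHM} for $n\ge5$. The main term has size $T^{n-2}$, while the exponential sum has typical size $T^{n/2}$. For $n=4$ these are equal, so no estimate of the absolute value of the sum can succeed.

\subsection*{Main statements}
From now on $Q$ is a nondegenerate indefinite real form of rank $4$, and $I$ is a nonempty bounded open interval. Let $\Omega\subset\RR^4$ be the open star-shaped set $\|x\|<\rho(x/\|x\|)$, where $\rho$ is a positive continuous function on the unit sphere. Put
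\[
\NT(T,\xi)=\#\{x\in\ZZ^4\cap T\Omega:\ Q(x)\in\xi+I\}.
\]
Our first theorem needs no Diophantine condition.

\begin{theorem}\label{thm:all}
Let $Q$ be irrational, and let $\mathcal K$ be a compact subset of the open interval $Q(\Omega)$. Then for all large $T$ and all $\xi\in T^2\mathcal K$,
\[
\NT(T,\xi)\gg\frac{T^2}{(\log\log T)^2}.
\]
\end{theorem}

Taking $\Omega$ to be the unit ball, and $\mathcal K$ to be a point near an end of $Q(\Omega)$, we obtain the following.

\begin{corollary}
Let $Q$ be irrational and $\eps>0$. As $|\xi|\to\infty$,
\[
\min\{\|x\|:x\in\ZZ^4,\ |Q(x)-\xi|<\eps\}\sim\min\{\|x\|:x\in\RR^4,\ Q(x)=\xi\}.
\]
\end{corollary}

We call a real quadratic form $Q$ \emph{Diophantine} if there is $N$ such that $\|Q-F/k\|>k^{-N}$ for all integral forms $F$ and all real $k\ge2$. This is the condition ``not EWAS'' of \cite{EMM2}. It holds for almost every form, and for every irrational form with algebraic coefficients. Let $d\sigma$ denote surface measure, and put
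\[
\nu(u)=\int_{\Omega\cap\{Q=u\}}\frac{d\sigma}{\|\nabla Q\|}.
\]
Let $\NT^*(T,\xi)$ count those vectors in the definition of $\NT(T,\xi)$ for which $Q(x)\neq0$.

\begin{theorem}\label{thm:dioph}
Let $Q$ be Diophantine. Assume that $\partial\Omega$ meets each level set of $Q$ in a set of surface measure zero, as is the case for a ball. Then, as $T\to\infty$,
\[
\sup_{\xi\in\RR}\,\bigl|\NT^*(T,\xi)-|I|\,\nu(\xi/T^2)\,T^2\bigr|=o(T^2).
\]
\end{theorem}

The Laplace eigenvalues $\lambda_j$ of a flat $2$-torus are the values on $\ZZ^2$ of a positive definite binary form $B$. Let $c_B$ be the area of $\{B<1\}$. Theorem \ref{thm:dioph} shows that the Poisson pair correlation of \cite{EMM2} persists at all separations.

\begin{corollary}\label{cor:tori}
If $B$ is Diophantine, then uniformly in $\xi\in\RR$,
\[
\#\{(j,l):\lambda_j,\lambda_l<R,\ 0\ne\lambda_j-\lambda_l\in\xi+I\}=c_B^2|I|\max(R-|\xi|,0)+o(R).
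\]
\end{corollary}

In signature $(3,1)$, the asymptotic formula at a fixed target holds for every irrational form. The uniform formula does not.

\begin{proposition}\label{prop:fail}
Fix $\Omega$ and $I$. In each indefinite signature there is a dense $G_\delta$ set of forms $Q$ for which $\NT(T_j,\xi_j)/T_j^2\to\infty$ along some sequences $T_j\to\infty$ and $\xi_j\to\infty$.
\end{proposition}

As in \cite{Mk} and \cite{BGHM}, we regard the exponential sum as a theta function evaluated along an expanding horocycle. The target then appears as a character that twists the horocycle average. On compact sets, the twisted average tends to zero by the theorems of Ratner and Shah and by mixing. The averaging device used here is that of Venkatesh \cite{Ve}. This gives the small gain needed beyond square-root cancellation.

The main difficulty is the cusp, because the required moment of the height function is exactly the critical one. We show that an excess of high excursions forces $Q$ to lie within $T^{-2+\kappa}$ of a multiple of an integral form of height at most $T^\kappa$. We use the height function of Benoist and Quint \cite{BQ} and the linearization method of \cite{DM}. The idea of passing a critical moment by avoiding near-rational configurations is due to Kim \cite{Kim}, who worked with the orthogonal group of a ternary form. In the remaining, nearly rational, case we use Kloosterman's method \cite{Kl}.

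Theta functions and homogeneous dynamics have recently been combined for diagonal forms of signature $(3,3)$ in \cite{KMW}, and for systems of $R$ integral forms in at least $4R+1$ variables in \cite{KY}. Bourgain \cite{Bou} considered targets of order $T^2$ for generic diagonal ternary forms. Our argument gives no rate in Theorem \ref{thm:dioph}, and we do not treat rank $3$ or finite places.

Section 2 contains the estimates in the cusp, and Section 3 the twisted equidistribution. Section 4 treats forms close to integral forms. The statements above are proved in Section 5.

\medskip
\noindent\textbf{Notation.} We write $e(z)=e^{2\pi iz}$, and always $T=e^{\tau/2}\geq1$. The norm of a form is the largest absolute value of its coefficients. Vectors have the Euclidean norm and matrices the operator norm. Implied constants may depend on $Q$ and on other fixed data, but not on $T$ or $\xi$.

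\section{Symplectic lattices}

Write $Q(x)=\frac12x^{\mathsf t}Ax$ with $A$ symmetric. After rescaling $Q$, we assume that $|\det A|=1$. Let $\WW=\RR^2\otimes\RR^4$, and write $(y,x)$ for $e_1\otimes y+e_2\otimes x$. The group $\SL_2(\RR)$ acts on the first factor, and we put
\[
u_t(y,x)=(y+tx,x),\qquad a_\tau(y,x)=(e^{\tau/2}y,e^{-\tau/2}x).
\]
This action preserves the symplectic form $y^{\mathsf t}Ax'-y'^{\mathsf t}Ax$. The lattice
\[
\Lambda=A^{-1}\ZZ^4\oplus\ZZ^4
\]
has covolume $1$ and is self-dual for this form.

For a symplectic map $h$, let $\lambda_1(h)\le\dots\le\lambda_8(h)$ be the successive minima of $h\Lambda$. Mahler's transference theorem gives $\lambda_i\lambda_{9-i}\asymp1$, so that $\lambda_4\ll1\ll\lambda_5$. Put
\[
\alpha(h)=\bigl(\lambda_1(h)\lambda_2(h)\lambda_3(h)\lambda_4(h)\bigr)^{-1}.
\]
For $R\ge1$, the ball of radius $R$ contains $O(R^8\alpha(h))$ points of $h\Lambda$.

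\subsection{A height function}
For $v\in\bigwedge^i\WW$, write $v=v_0+\dots+v_4$, where $v_d$ lies in the isotypic component of $\mathrm{Sym}^d\RR^2$. These components are orthogonal, and $v_d=0$ for $d>i$. The highest weight part of $u_rv_d$ is a polynomial in $r$ of degree at most $d$, whose largest coefficient has size $\asymp\|v_d\|$. Hence, if $d\ge1$ and $v_d\ne0$, then for all $\sigma\ge0$ and $y>0$,
\begin{equation}\label{eq:sub}
\bigl|\{r\in[0,1]:\|a_\sigma u_rv_d\|\le y^de^{d\sigma/2}\|v_d\|\}\bigr|\ll y .
\end{equation}

For $R>0$, put $\|v\|_R=\max_dR^d\|v_d\|$. If $R=e^{\sigma/2}\ge1$, then $\|a_\sigma u_rv\|\ll\|v\|_R$ for all $r\in[0,1]$. By \eqref{eq:sub}, the reverse inequality holds outside a set of measure $1/3$.

A primitive subgroup $\Delta\subset\Lambda$ of rank $i$ has a Pl\"ucker vector $v_\Delta\in\bigwedge^i\Lambda$. Let $v_\cap$ and $v_+$ correspond to $\Delta\cap\Delta'$ and to the saturation of $\Delta+\Delta'$. We have $\|hv_\cap\|\|hv_+\|\le\|hv_\Delta\|\|hv_{\Delta'}\|$ for every $h$. Apply this to $a_\sigma u_rh$, with $r$ outside the exceptional sets of both $hv_\cap$ and $hv_+$. We get an absolute constant $C_0$ such that
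\begin{equation}\label{eq:submod}
\|hv_\cap\|_R\,\|hv_+\|_R\le C_0^2\,\|hv_\Delta\|_R\,\|hv_{\Delta'}\|_R\qquad(R\ge1).
\end{equation}

Let $\eps>0$ be small, and put $\eps_i=\eps^{i(8-i)}$. Following \cite{BQ}, define for $0\neq v\in\bigwedge^i\WW$ with $1\le i\le7$
\[
\varphi(v)=\begin{cases}\min_{d\ge1}(\eps_i/\|v_d\|)^{1/d}&\text{if }\|v_0\|\le\eps_i,\\0&\text{otherwise.}\end{cases}
\]
Thus $\varphi(v)\ge R$ if and only if $\|v\|_R\le\eps_i$. For $h\in\SL_2(\RR)$ we have $\varphi(hv)\le\|h\|\varphi(v)$. We take $\eps$ so small that $\varphi\le1$ on the nonzero vectors of each $\bigwedge^i\Lambda$, and we define
\[
f(h)=\max\Bigl\{1,\ \sup_{1\le\operatorname{rank}\Delta\le7}\varphi(hv_\Delta)\Bigr\}.
\]
Then $f(h)\le\|h\|$ and $f(h'h)\le\|h'\|f(h)$. The supremum is attained when $f(h)>1$. If $\|v\|\le\eps_i$, then $\varphi(v)\ge(\eps_i/\|v\|)^{1/i}$. Therefore
\begin{equation}\label{eq:covol}
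\|hb_1\wedge\dots\wedge hb_i\|\gg f(h)^{-i}\quad\text{for independent }b_1,\dots,b_i\in\Lambda,\ i\le4 .
\end{equation}
Finally, we apply \eqref{eq:sub} to the component at which the minimum defining $\varphi(v)$ is attained. When $\varphi(v)<\infty$, this gives
\begin{equation}\label{eq:weak}
\bigl|\{r\in[0,1]:\varphi(a_\sigma u_rv)\ge y\}\bigr|\ll e^{-\sigma/2}\varphi(v)/y,
\end{equation}
with an absolute implied constant.

\begin{lemma}\label{lem:moment}
Let $1<s<2$, and let $\eps$ be small in terms of $s$ and $Q$. For every bounded interval $J$,
\[
\sup_{\tau\ge0}\int_Jf(a_\tau u_t)^s\,dt<\infty .
\]
\end{lemma}

\begin{proof}
Put $B=2e^{\sigma/2}$, so that $\|a_\sigma u_r\|\le B$ for $r\in[0,1]$. Integrating \eqref{eq:weak} over $y\le B\varphi(v)$ gives
\[
\int_0^1\varphi(a_\sigma u_rv)^s\,dr\ll_s e^{-(1-s/2)\sigma}\varphi(v)^s .
\]
Fix $\sigma\ge1$ so that the left side is at most $\varphi(v)^s/14$. We claim that
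\begin{equation}\label{eq:drift}
\int_0^1f(a_\sigma u_rh)^s\,dr\le\tfrac12f(h)^s+B^{3s}.
\end{equation}

This is clear if $f(h)<B^2$. Otherwise put $R=f(h)/B^2\geq1$, and call $\Delta$ \emph{leading} if $\varphi(hv_\Delta)\ge R$. Since $f(a_\sigma u_rh)\ge BR>1$, this value of $f$ is attained at a leading subgroup. So it suffices to show that there is at most one leading subgroup of each rank.

Suppose that there are two of rank $i$, with intersection of rank $i-j$, where $j\geq 1$. We have $\eps_i^2=\eps^{2j^2}\eps_{i-j}\eps_{i+j}$. By \eqref{eq:submod}, one of $v_\cap,v_+$, say $v$ of rank $l$, satisfies $\|hv\|_R\le C_0\eps\eps_l$. If $(2B^2)^4C_0\eps<1$, it follows that $\|hv\|_{2f(h)}<\eps_l$. For $l=0$ or $8$, both sides are equal to $1$. For other $l$, we get $\varphi(hv)\ge2f(h)$. Both are impossible, and \eqref{eq:drift} follows.

Now use $a_{\tau+\sigma}u_{t+re^{-\tau}}=a_\sigma u_ra_\tau u_t$ and average over $r\in[0,1]$. If $J_1$ is the $e^{-\tau}$-neighborhood of $J$, then
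\[
\int_Jf(a_{\tau+\sigma}u_t)^s\,dt\le\tfrac12\int_{J_1}f(a_\tau u_t)^s\,dt+B^{3s}|J_1|.
\]
Iterate this down to $\tau\in[0,\sigma)$. All the intervals remain in the $2$-neighborhood of $J$, and the lemma follows.
\end{proof}

\subsection{Excursions into the cusp}
Since $\alpha\ll f^4$, Lemma \ref{lem:moment} bounds the moments of $\alpha$ of order less than $1/2$. We need uniform integrability at the exponent $1/2$ itself.

Let $0<\kappa<1/2$. We call $T$ \emph{$\kappa$-resonant} if there are an integral form $F$ and a real number $k>0$ such that
\begin{equation}\label{eq:res}
\|F\|\le T^\kappa,\qquad\|Q-F/k\|\le T^{-2+\kappa}.
\end{equation}

\begin{proposition}\label{prop:tail}
For each $\kappa$ there is $\eta>0$ with the following property. Let $J$ be a bounded interval and let $c>0$. If $T$ is not $\kappa$-resonant, then for all $M\ge1$,
\[
\int_{\{t\in J:\ |t|\ge c/T,\ \alpha(a_\tau u_t)\ge M\}}\alpha(a_\tau u_t)^{1/2}\,dt\ll M^{-\eta/2}.
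\]
\end{proposition}

\begin{proof}
Put $g_t=a_\tau u_t$ and
\[
E=E_m=\{t\in J:\ |t|\ge c/T,\ e^{2m}\le\alpha(g_t)<e^{2m+2}\}.
\]
It suffices to prove that $|E|\ll e^{-(1+\eta)m}$ for large integers $m$. Since $\alpha(g_t)\ll f(g_t)^4\ll e^{2\tau}$, we may assume that $m\le\tau+O(1)$. We may also assume that $J\supset[0,1]$. Let $J'$ be the $2$-neighborhood of $J$.

Let $\delta>0$ be small, and put
\[
\eta=\delta/12,\qquad K=e^{\delta m},\qquad\tau'=\tau-(1-\delta)m,\qquad g'_t=a_{\tau'}u_t .
\]
Then $\tau'\ge0$ for large $m$. Choose $s\in[7/4,2)$ with $s(\frac12+\eta)\ge1+\eta$, and then choose $\eps$ as in Lemma \ref{lem:moment}.

In this proof $X\lesssim Y$ means $X\le K^CY$ with an \emph{absolute} constant $C$, and $O_*(Y)$ is a quantity of norm $\lesssim Y$. We take $m$ so large that $K$ exceeds all other implied constants. Finitely many exponents $C$ occur, and none depends on $\delta$. We choose $\delta\le\kappa/(4C)$ for all of them. Then $K^C\le T^\kappa$ and $e^{-m}\le K^{-8C}$.

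\medskip
\noindent\textbf{Step 1: going back in time.}
Let $E'$ be the set of $t\in E$ with $f(g_t)\le e^{m/2}K^{1/12}$. By Lemma \ref{lem:moment}, $|E\setminus E'|\ll e^{-(1+\eta)m}$.

For $t\in E'$, choose independent $b_1,\dots,b_4\in\Lambda$ with $\|g_tb_i\|=\lambda_i(g_t)$. By \eqref{eq:covol},
\[
\lambda_4(g_t)\ll\alpha(g_t)^{-1}f(g_t)^3\le e^{-m/2}K^{1/4}.
\]
Since $e^{\tau-\tau'}=e^m/K$, we obtain
\begin{equation}\label{eq:basis}
g'_tb_i=(y_i,x_i),\qquad\|y_i\|\ll e^{-m}K^{3/4},\qquad\|x_i\|\ll K^{-1/4}.
\end{equation}

Partition $\RR$ into intervals $P=[t_P,t_P+e^{-\tau'})$. If $t\in E'\cap P$, then $\|g'_{t_P}b_i\|\ll K^{-1/4}$, while $\lambda_5\gg1$. Hence the span of the $b_i$ depends only on $P$. Let $v$ be the Pl\"ucker vector of its intersection with $\Lambda$. For $t\in E'\cap P$ we have $\|g_tv\|\le e^{-2m}$, and so $\varphi(g_tv)\gg e^{m/2}$. Moreover $g_t=a_{\tau-\tau'}u_rg'_{t_P}$ with $r=e^{\tau'}(t-t_P)\in[0,1]$. Thus \eqref{eq:weak} gives
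\begin{equation}\label{eq:local}
|E'\cap P|\ll|P|\,e^{-m}K^{1/2}f(g'_{t_P}).
\end{equation}

On $P$ we have $f(g'_t)\asymp f(g'_{t_P})$. By Lemma \ref{lem:moment}, the intervals with $f(g'_{t_P})>K$ contribute $O(e^{-m}K^{1/2}K^{1-s})=O(e^{-m}K^{-1/4})$ to $|E'|$. Call $P$ \emph{active} if it meets $E'$ and $f(g'_{t_P})\le K$. If the active intervals have total length at most $K^{-2}$, then by \eqref{eq:local} they contribute $O(e^{-m}K^{-1/2})$, and we are done.

So assume that their total length exceeds $K^{-2}$. We will show that $T$ is $\kappa$-resonant. Mark one point $t\in E'$ in each active interval. At a marked point $f(g'_t)\ll K$, so \eqref{eq:covol} and \eqref{eq:basis} give
\begin{equation}\label{eq:det}
\lambda_1(g'_t)\gg K^{-1},\qquad|\det(x_1,\dots,x_4)|\gg K^{-4}.
\end{equation}

\medskip
\noindent\textbf{Step 2: the case $e^{\tau'}\le K^4$.}
Here $e^{-m}\lesssim T^{-2}$. Take a marked point $t$, and write $b_i=(A^{-1}p_i,q_i)$ with $p_i,q_i\in\ZZ^4$. By \eqref{eq:basis}, $\|q_i\|\lesssim1$ and $\|p_i+tAq_i\|\lesssim T^{-2}$. By \eqref{eq:det}, the $q_i$ are independent. Hence $tA=S+O_*(T^{-2})$ for a rational matrix $S$ whose entries have numerators and a common denominator $\lesssim1$. Since $|t|\ge c/T$, we have $S\ne0$, and therefore $|t|\gtrsim1$. Dividing by $t$ gives \eqref{eq:res}.

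From now on $e^{\tau'}>K^4$.

\medskip
\noindent\textbf{Step 3: ten almost invariant vectors.}
Group the intervals $P$ into blocks of $\lfloor K^3\rfloor$ consecutive ones. Let $\mathcal R\subset J'$ be the union of the blocks that contain at least five active intervals. The active intervals outside $\mathcal R$ have total length $O(K^{-3})$, so
\begin{equation}\label{eq:rich}
|\mathcal R|\ge\tfrac12K^{-2}.
\end{equation}

Let $t\in\mathcal R$. Its block contains marked points $t_1,t_2,t_3$ at mutual distances at least $e^{-\tau'}$. Put $r_j=e^{\tau'}(t-t_j)$ and $\ell_j=(r_j,1)\in\RR^2$. Then $|r_j|\le K^3$, the $r_j$ are $1$-separated, and $g'_t=u_{r_j}g'_{t_j}$. Let $b_{j,i}$ and $x_{j,i}$ be the vectors in \eqref{eq:basis} for the point $t_j$. We have
\[
g'_tb_{j,i}=\ell_j\otimes x_{j,i}+O_*(e^{-m}).
\]

By \eqref{eq:det}, the eight vectors $g'_tb_{1,i},g'_tb_{2,i}$ form a matrix which, together with its inverse, is $O_*(1)$. So the $b_{1,i}$ and $b_{2,i}$ generate a subgroup of index $N\lesssim1$ in $\Lambda$. Write $Nb_{3,i}=b'_i+b''_i$, where $b'_i$ is an integral combination of the $b_{1,l}$ and $b''_i$ is one of the $b_{2,l}$. Also write $\ell_3=\beta_1\ell_1+\beta_2\ell_2$, so that $K^{-3}\le|\beta_1|,|\beta_2|\le K^3$. The bound on the inverse matrix gives
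\[
g'_tb'_i=N\beta_1\,\ell_1\otimes x_{3,i}+O_*(e^{-m}),\qquad
g'_tb''_i=N\beta_2\,\ell_2\otimes x_{3,i}+O_*(e^{-m}).
\]
In particular, the $b'_i$ and $b''_i$ form a basis of $\WW$. Hence the ten vectors
\[
b'_i\wedge b''_l+b'_l\wedge b''_i\in\textstyle\bigwedge^2\Lambda\qquad(1\le i\le l\le4)
\]
are linearly independent.

The vector $(\ell_1\otimes x)\wedge(\ell_2\otimes x)$ is $\SL_2(\RR)$-invariant for every $x$, and so are its polarizations. Every $z\in\bigwedge^2\WW$ has the form $z_0+z_2$. We conclude that there is an absolute constant $C_1\geq1$ such that, for each $t\in\mathcal R$, we have $\lambda_1(g'_t)\ge K^{-C_1}$ and there are ten independent $z\in\bigwedge^2\Lambda$ with
\begin{equation}\label{eq:ten}
\|z_0\|\le K^{C_1},\qquad\|g'_tz_2\|\le K^{C_1}e^{-m}.
\end{equation}

\medskip
\noindent\textbf{Step 4: linearization.}
Put $C_2=1001C_1+8$. Call $z$ \emph{persistent} if $\|g'_tz_2\|\le K^{C_2}e^{-m}$ for all $t\in J'$. We claim that for some $t\in\mathcal R$, all ten vectors are persistent.

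Consider the pairs $(z,U)$, where $z\in\bigwedge^2\Lambda$ is not persistent, $\|z_0\|\le K^{C_1}$, and $U$ is a component of
\[
\{t\in J':\|g'_tz_2\|\le K^{C_2}e^{-m}\}
\]
that meets $\mathcal R$. The function $\|g'_tz_2\|^2$ is a polynomial in $t$ of degree at most $4$, and it equals $K^{2C_2}e^{-2m}$ at an endpoint of $U$. By the Remez inequality, \eqref{eq:ten} holds on a subset of $U$ of measure $O(K^{(C_1-C_2)/2}|U|)$.

To bound $\sum|U|$, we use the theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}. In our setting it says the following. If $0<y\le1/8$ and $\sup_{t\in U}\|g'_tv_\Delta\|\ge y$ for every nonzero primitive $\Delta$, then $\lambda_1(g'_t)\gg y$ on at least half of $U$. Since $U$ meets $\mathcal R$, we may take $y\asymp K^{-8C_1}$.

At a point where $\lambda_1(g'_t)\gg K^{-8C_1}$, the $28$-dimensional lattice $\bigwedge^2g'_t\Lambda$ has minimum $\gg K^{-16C_1}$. It therefore has at most $K^{500C_1}$ vectors of norm at most $2K^{C_1}$. So such a point lies in $U$ for at most $K^{500C_1}$ pairs $(z,U)$. Hence $\sum|U|\ll K^{500C_1}$. If the claim were false, we would get
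\[
|\mathcal R|\ll K^{500C_1+(C_1-C_2)/2}=K^{-4},
\]
contrary to \eqref{eq:rich}.

If $z$ is persistent, then \eqref{eq:sub} with $d=2$ gives $\|z_2\|\lesssim e^{-m-\tau'}\le T^{-2}$. We have found ten independent vectors $z\in\bigwedge^2\Lambda$ with
\begin{equation}\label{eq:zero}
\|z\|\lesssim1,\qquad\|z_2\|\lesssim T^{-2}.
\end{equation}

\medskip
\noindent\textbf{Step 5: the rational approximation.}
The components of such a $z$ in $\bigwedge^2(e_1\otimes\RR^4)$ and $\bigwedge^2(e_2\otimes\RR^4)$ have norm at most $\|z_2\|$. They lie in fixed lattices, so they vanish. The remaining component, in $(e_1\otimes\RR^4)\wedge(e_2\otimes\RR^4)$, has coefficient matrix $A^{-1}Z$ with $Z$ integral. Its antisymmetric part corresponds to $z_2$. Thus \eqref{eq:zero} gives independent integral matrices $Z_1,\dots,Z_{10}$ with
\[
\|Z_j\|\lesssim1,\qquad\|Z_jA-AZ_j^{\mathsf t}\|\lesssim T^{-2}.
\]

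Let $\mathcal Y$ be the space of real symmetric $Y$ such that $Z_jY=YZ_j^{\mathsf t}$ for all $j$. It is defined by linear equations with integral coefficients of size $\lesssim1$. By Cramer's rule, it is spanned by integral matrices of norm $\lesssim1$, and it contains a matrix $A_1=A+O_*(T^{-2})$. In particular, $A_1$ is invertible.

The ten matrices $A_1^{-1}Z_j$ are symmetric and independent, so they span the space of symmetric matrices. Hence each $Y\in\mathcal Y$ satisfies $A_1SY=YSA_1$ for all symmetric $S$. Taking $S$ to be the identity gives $A_1^{-1}Y=YA_1^{-1}$. This matrix then commutes with every symmetric $S$, so it is scalar. Therefore $\mathcal Y=\RR A_1$, and $A_1$ is a multiple of an integral matrix of norm $\lesssim1$. This proves \eqref{eq:res}.
\end{proof}

\section{Equidistribution property for twisted averages}

Fix $w\in C_c^\infty(\RR^4)$, and put
\[
S_T(t)=\sum_{x\in\ZZ^4}w(x/T)e(-tQ(x)),\qquad S^0_T(t)=\int_{\RR^4}w(x/T)e(-tQ(x))\,dx .
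\]
Expand $|S_T(t)|^2$ in terms of the difference $q$ of the two variables, and apply Poisson summation to the other variable. This gives
\begin{equation}\label{eq:weyl}
|S_T(t)|^2\ll T^4\sum_{\|q\|\ll T}\ \sum_{p\in\ZZ^4}(1+T\|p+tAq\|)^{-20}\ll T^4\alpha(a_\tau u_t).
\end{equation}

We recall the automorphic nature of $S_T$ (see \cite{LV}). Let $G$ be the metaplectic double cover of the symplectic group of $\WW$, and let $\pi$ be its Weil representation on Schwartz functions on $\RR^4$. Let $H\subset G$ be the connected subgroup lying over $\SL_2(\RR)$. It is a simple Lie group with finite center. We keep the names $u_t$ and $a_\tau$ for the lifted one-parameter subgroups, which act by
\[
\pi(u_t)w(x)=e(tQ(x))w(x),\qquad\pi(a_\tau)w(x)=T^2w(Tx).
\]
The function $\Theta(g)=\sum_{x\in\ZZ^4}(\pi(g^{-1})w)(x)$ is continuous. It is right invariant under a subgroup $\Gamma$ of finite index in the stabilizer of $\Lambda$ in $G$. Put $X=G/\Gamma$ and $x_0=\Gamma\in X$. Then
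\begin{equation}\label{eq:theta}
S_T(t)=T^2\,\Theta(a_\tau u_tx_0).
\end{equation}
By Mahler's criterion, the sets $\{\alpha\le M\}$ are compact in $X$.

\begin{theorem}[Ratner \cite{Ra}, Shah {\cite[Theorem 1.4]{Sh}}]\label{thm:shah}
The closure of $Hx_0$ is a homogeneous space, and $H$ acts ergodically with respect to its invariant probability measure $\mu$. For $\psi\in L^1(\RR)$ and bounded continuous $\Phi$ on $X$,
\[
\lim_{\tau\to\infty}\int\psi(t)\Phi(a_\tau u_tx_0)\,dt=\int\psi\,dt\int\Phi\,d\mu .
\]
\end{theorem}

Shah's theorem is stated for the powers of $a_1$. The version above follows by applying it to the translates of $\Phi$ by $a_\sigma$, $0\le\sigma\le1$. We will not need to identify $\mu$.

\begin{lemma}\label{lem:twist}
Let $\psi\in C_c(\RR)$, and let $\Phi$ be bounded and continuous with $\int\Phi\,d\mu=0$. Then
\[
\lim_{\tau\to\infty}\ \sup_{\xi\in\RR}\Bigl|\int\psi(t)e(t\xi)\Phi(a_\tau u_tx_0)\,dt\Bigr|=0 .
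\]
\end{lemma}

\begin{proof}
Fix $L\ge1$. Replace $t$ by $t+rT^{-2}$ and average over $r\in[0,L]$. Since $\psi$ is uniformly continuous, the integral equals
\[
\int\psi(t)e(t\xi)\,\frac1L\int_0^Le(r\xi T^{-2})\Phi(u_ra_\tau u_tx_0)\,dr\,dt+o(1),
\]
uniformly in $\xi$. By the Cauchy--Schwarz inequality, the square of the absolute value of the first term is at most
\[
\frac{\|\psi\|_1}{L^2}\int_0^L\!\!\int_0^L\Bigl|\int|\psi(t)|\,\Phi(u_ra_\tau u_tx_0)\overline{\Phi(u_{r'}a_\tau u_tx_0)}\,dt\Bigr|\,dr\,dr'.
\]
This expression does not involve $\xi$. By Theorem \ref{thm:shah}, it converges to
\[
\frac{\|\psi\|_1^2}{L^2}\int_0^L\!\!\int_0^L\Bigl|\int_X\Phi(u_{r-r'}x)\overline{\Phi(x)}\,d\mu(x)\Bigr|\,dr\,dr'.
\]
By the Howe--Moore theorem \cite{HM}, the ergodic action of $H$ is mixing. So the last expression tends to $0$ as $L\to\infty$.
\end{proof}

Put $\nu_w(u)=\int_{\{Q=u\}}w\,d\sigma/\|\nabla Q\|$. This function has compact support. It is continuous, also at $u=0$, because a ball of radius $r$ around the origin contributes $O(r^2)$ uniformly in $u$.

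\begin{proposition}\label{prop:smooth}
Let $\psi\in C_c(\RR)$, and assume that $\phi(u)=\int\psi(t)e(-tu)\,dt$ is integrable. Fix $\kappa$. If $T\to\infty$ through values that are not $\kappa$-resonant, and $|\xi|\to\infty$, then
\[
\sum_{x\in\ZZ^4}w(x/T)\phi(Q(x)-\xi)=T^2\nu_w(\xi/T^2)\int\phi\,du+o(T^2).
\]
\end{proposition}

\begin{proof}
The left side is $\int\psi(t)e(t\xi)S_T(t)\,dt$. If we replace $S_T$ by $S_T^0$, we get
\[
T^2\int\phi(u)\,\nu_w\bigl((\xi+u)/T^2\bigr)\,du,
\]
which is the main term up to $o(T^2)$.

Let $c>0$ be small in terms of $w$ and $Q$. For $|t|\le c/T$, Poisson summation and integration by parts give $S_T(t)=S_T^0(t)+O(1)$. For all $t\neq0$ we have $S^0_T(t)\ll|t|^{-2}$, by the formula for the Fourier transform of $e(-tQ)$. In view of \eqref{eq:theta}, it remains to prove that
\begin{equation}\label{eq:minor}
\int_{|t|\ge c/T}\psi(t)e(t\xi)\Theta(a_\tau u_tx_0)\,dt\to0 .
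\end{equation}

Let $\chi:X\to[0,1]$ be continuous, of compact support, and equal to $1$ on $\{\alpha\le M\}$. By \eqref{eq:weyl} and Proposition \ref{prop:tail}, replacing $\Theta$ by $\chi\Theta$ changes \eqref{eq:minor} by $O(M^{-\eta/2})$. The range $|t|<c/T$ can then be restored at a cost $O_\chi(1/T)$. By Lemma \ref{lem:twist}, the resulting integral is
\[
\int\chi\Theta\,d\mu\cdot\int\psi(t)e(t\xi)\,dt+o(1).
\]
This tends to $0$ since $|\xi|\to\infty$. Finally let $M\to\infty$.
\end{proof}

\section{Forms close to integral forms}

In this section $F$ is a primitive integral form of rank $4$, and $D\ne0$ is the determinant of its Hessian matrix. For $n\ne0$, put
\[
\sigma_p(n)=\lim_{j\to\infty}p^{-3j}\#\{x\bmod p^j:F(x)\equiv n\},\qquad\fS(n)=\prod_p\sigma_p(n).
\]
We need Kloosterman's asymptotic formula (\cite{Kl}; see also \cite{HB} and \cite{BD}) with polynomial dependence on both the form and the weight. We include the proof.

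\begin{proposition}\label{prop:kloo}
There is an absolute constant $C_3$ with the following property. Let $0<\kappa<1/10$, $\|F\|\le T^\kappa$ and $0<|n|\le T^3$. Let $W$ be smooth and supported in a fixed ball, with $\partial^jW\ll_jT^{\kappa|j|}$ for every multi-index $j$. Then
\[
\sum_{\substack{x\in\ZZ^4\\F(x)=n}}W(x/T)=\fS(n)\,\fJ(W,n)\,T^2+O(T^{3/2+C_3\kappa}),
\]
where $\fJ(W,n)=\int_{\{F=n/T^2\}}W\,d\sigma/\|\nabla F\|$. The implied constant does not depend on $F$ or $n$.
\end{proposition}

\begin{proof}
In this proof $X\lesssim Z$ means $X\ll T^{C\kappa}Z$ with $C$ absolute. Use the Farey dissection of order $Y=\lfloor T\rfloor$. The arc around $a/q$ consists of the points $a/q+z$ with
\[
-\frac1{q(q+q')}\le z<\frac1{q(q+q'')},
\]
where $q',q''\in(Y-q,Y]$ satisfy $aq'\equiv-aq''\equiv1\pmod q$. Given $q$ and $z$, let $\mathcal A(q,z)$ be the set of reduced residues $a$ for which this holds. It is defined by restricting the inverse $\bar a$ to an interval modulo $q$. It is empty if $|z|>1/(qY)$, and it contains all reduced residues if $|z|<1/(2qY)$.

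Apply Poisson summation in each residue class modulo $q$, and put $\beta=zT^2$. The sum in the proposition becomes
\begin{equation}\label{eq:farey}
T^2\sum_{q\le Y}q^{-4}\sum_{c\in\ZZ^4}\int G(q,c,\beta)\,\mathcal I(\beta,Tc/q)\,e(-\beta n/T^2)\,d\beta,
\end{equation}
where
\[
G(q,c,\beta)=\sum_{a\in\mathcal A(q,\beta/T^2)}\ \sum_{b\bmod q}e\Bigl(\frac{a(F(b)-n)+c\cdot b}q\Bigr)
\]
and $\mathcal I(\beta,\gamma)=\int W(y)e(\beta F(y)-\gamma\cdot y)\,dy$.

We first bound $G$. Completing the sum over $a$ inserts a factor $e(h\bar a/q)$ and costs $O(\log2q)$. Write $q=q_1q_2$, where $q_1\mid(2D)^\infty$ and $(q_2,2D)=1$. The complete sum factors accordingly.

Modulo $q_1$, squaring the sum over $b$ shows that it is at most $q_1^2|D|^{1/2}$ in absolute value. We sum trivially over $a$. Modulo $q_2$, the sum over $b$ is a product of four Gauss sums. It equals $(\frac D{q_2})q_2^2e(h'\bar a/q_2)$ with $h'$ independent of $a$. So the sum over $a$ is a Kloosterman sum, and Weil's bound applies. For every $\eps>0$ we obtain
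\[
G(q,c,\beta)\ll_\eps g(q):=|D|^{1/2}q^{5/2+\eps}q_1^{1/2}(n,q_2)^{1/2}.
\]
The same bound holds for the sum $G(q)$ with $c=0$ and all reduced $a$. Summing first over $q_2$ and then over $q_1$ gives
\begin{equation}\label{eq:gsum}
\sum_{q\le Z}q^{-3}g(q)\ll_\eps|D|^{1/2}|nD|^\eps Z^{1/2+\eps}\qquad(Z\ge1).
\end{equation}
We take $\eps=\kappa$.

Next, $\mathcal I(\beta,\gamma)\ll\min(1,|\beta|^{-2}\|\widehat W\|_1)\lesssim(1+|\beta|)^{-2}$. If $\|\gamma\|\ge T^{3\kappa}(1+|\beta|)$, then integration by parts gives $\mathcal I(\beta,\gamma)\ll_N\|\gamma\|^{-N}$ for all $N$, and these terms of \eqref{eq:farey} are negligible. Since $|\beta|\ll T/q$, the other terms have $\|c\|\lesssim1$.

Among them, those with $c\ne0$ or $|\beta|\ge T^2/(2qY)$ satisfy $1+|\beta|\gtrsim T/q$. Over this range the integral of $(1+|\beta|)^{-2}$ is $\lesssim q/T$. By \eqref{eq:gsum}, their total contribution is
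\[
\lesssim T\sum_{q\le Y}q^{-3}g(q)\lesssim T^{3/2}.
\]

In the remaining terms $G(q,c,\beta)=G(q)$. We extend the integral to all $\beta\in\RR$ with the same error, and it becomes $\fJ(W,n)\lesssim1$ by Fourier inversion. Finally, \eqref{eq:gsum} shows that $\sum_qq^{-4}G(q)=\fS(n)$ converges absolutely, and that its part with $q>Y$ is $\lesssim T^{-1/2}$.
\end{proof}

Since $F$ is primitive, it takes an odd value $n_0=F(x^0)$ with $x^0\in\ZZ^4$. Let $P$ be the product of the odd primes $p$ modulo which $F$ has rank one. For each such $p$, write $F\equiv c_pL_p^2\pmod p$ with $L_p$ linear. Define
\[
\varrho(n)=\prod_{p\mid P}\Bigl(1+\Bigl(\frac{c_pn}p\Bigr)\Bigr)\quad\text{if }n\equiv n_0\ (\mathrm{mod}\ 8)\text{ and }(n,D)=1,
\]
and $\varrho(n)=0$ otherwise.

\begin{lemma}\label{lem:series}
With an absolute implied constant,
\begin{equation}\label{eq:series}
\fS(n)\gg\varrho(n)\prod_{p\mid nD}\Bigl(1-\frac1p\Bigr).
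\end{equation}
Moreover, for every bounded interval $\mathcal J$ and every $\eps>0$,
\begin{equation}\label{eq:rho}
\sum_{n\in\mathcal J}\varrho(n)=\frac{|\mathcal J|}8\prod_{p\mid D,\ p>2}\Bigl(1-\frac1p\Bigr)+O_\eps(|D|^{1/6+\eps}).
\end{equation}
\end{lemma}

\begin{proof}
Assume that $\varrho(n)>0$. For odd $p$, count the nonsingular solutions modulo $p$ and use Hensel's lemma. If $p\nmid2Dn$, then $\sigma_p=1-(\frac Dp)p^{-2}$. If $p\mid n$, then $p\nmid2D$ and
\begin{equation}\label{eq:split}
\sigma_p\ge1+\Bigl(\frac Dp\Bigr)\Bigl(\frac1p-\frac1{p^2}\Bigr)-\frac1{p^3}\ge1-\frac1p .
\end{equation}
If $p\mid D$ is odd, then all solutions are nonsingular, since $x\cdot\nabla F(x)\equiv2n$. In this case $\sigma_p=2$ when $p\mid P$, and $\sigma_p\ge1-1/p$ when $F$ has rank $2$ or $3$ modulo $p$.

As $x^0\cdot\nabla F(x^0)=2n_0$, some partial derivative at $x^0$ is not divisible by $4$. Fix the other three coordinates arbitrarily in the classes of $x^0$ modulo $8$. Hensel's lemma then solves $F(x)=n$ in the remaining one. So $\sigma_2\ge2^{-9}$, and \eqref{eq:series} follows.

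For \eqref{eq:rho}, expand the product as a sum over $d\mid P$, and detect coprimality to the odd part of $D$ by M\"obius inversion. The terms with $d=1$ give the main term, with an error $O_\eps(|D|^\eps)$. Every other nonzero term is, up to sign, a sum of the Jacobi symbol $(\frac\cdot d)$ over a progression whose difference is coprime to $d$. It is $O(d^{1/2}\log d)$ by the P\'olya--Vinogradov inequality. Finally $P^3\mid D$, because the Hessian has rank one modulo each $p\mid P$. Hence $d\le|D|^{1/3}$.
\end{proof}

\begin{proposition}\label{prop:resonant}
Let $\kappa$ be a sufficiently small absolute constant. Under the assumptions of Theorem \ref{thm:all}, its conclusion holds for all large $\kappa$-resonant $T$.
\end{proposition}

\begin{proof}
Take $F$ and $k$ as in \eqref{eq:res}. We may assume that $F$ is primitive. Then $k\asymp\|F\|\le T^\kappa$ and $0<|D|\ll k^4$. Since $Q$ is irrational, $k\to\infty$ as $T\to\infty$. By \eqref{eq:rho}, for every interval $\mathcal J$ of length $\gg k$,
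\begin{equation}\label{eq:many}
\sum_{n\in\mathcal J}\varrho(n)\gg\frac{k}{\log\log T}.
\end{equation}

Every $u\in Q(\Omega)$ is the value of $Q$ at a nonzero point of $\Omega$. Cover $\mathcal K$ by finitely many small compact intervals and treat each separately. After permuting coordinates, we may then assume that there is a closed box $B_1\times B'\subset\Omega$, with $B_1\subset\RR$ and $B'\subset\RR^3$, having two properties. First, $\partial_1Q\ne0$ on the box. Second, $Q(B_1\times\{y'\})$ contains a fixed neighborhood of $\mathcal K$ for each $y'\in B'$.

Choose $w\in C_c^\infty(\Omega)$ equal to $1$ on the box, and $\phi\in C_c^\infty(I)$ equal to $1$ on an open interval $I'$. We take both with values in $[0,1]$. Put $Q'=Q-F/k$ and
\[
W_n(y)=w(y)\,\phi\bigl(n/k+T^2Q'(y)-\xi\bigr).
\]
If $F(x)=n$, then $W_n(x/T)=w(x/T)\phi(Q(x)-\xi)$. Since $\|T^2Q'\|\le T^\kappa$, the function $W_n$ vanishes identically unless $|n/k-\xi|\ll T^\kappa$. This leaves $O(T^{2\kappa})$ integers $n$, and Proposition \ref{prop:kloo} applies to each nonzero one. Sum over those with $\varrho(n)>0$ and use \eqref{eq:series}. We get, for some $c>0$,
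\[
\NT(T,\xi)\ge\frac{cT^2}{\log\log T}\sum_n\varrho(n)\fJ(W_n,n)-O(T^{3/2+(C_3+2)\kappa}).
\]

On the box, $|\partial_1F|\asymp k$. Fix $y'\in B'$. The set of $y_1\in B_1$ with $T^2Q(y_1,y')-\xi\in I'$ is an interval, and $T^2F$ maps it onto an interval $\mathcal J(y')$ of length $\gg k$. For each integer $n\in\mathcal J(y')$, the corresponding point $y$ has $F(y)=n/T^2$ and $W_n(y)=1$. On the level sets of $F$ we have $d\sigma/\|\nabla F\|=dy'/|\partial_1F|$. Hence, by \eqref{eq:many},
\[
\sum_n\varrho(n)\fJ(W_n,n)\gg\frac1k\int_{B'}\sum_{n\in\mathcal J(y')}\varrho(n)\,dy'\gg\frac1{\log\log T}.
\]
The proposition follows if $(C_3+2)\kappa<1/2$ and $\kappa<1/10$.
\end{proof}

\section{The proof of the main theorems}

For bounded targets we use three known results. They concern the count $\NT(T,0)$ for a fixed open interval $I$.
\begin{enumerate}
\item If $Q$ is irrational, then $\liminf T^{-2}\NT(T,0)\ge|I|\nu(0)$ \cite{DM}.
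\item If $Q$ is irrational of signature $(3,1)$ or $(1,3)$, then $T^{-2}\NT(T,0)\to|I|\nu(0)$ \cite[Theorem 2.1]{EMM}.
\item The same limit holds if $Q$ is Diophantine of signature $(2,2)$ and $0\notin I$ \cite[Theorem 1.3]{EMM2}.
\end{enumerate}
By splitting $I$ at $0$, statements (2) and (3) hold for $\NT^*$ with any $I$. By comparison with finitely many fixed intervals, all of them hold uniformly for the translates $\xi+I$ with $\xi$ bounded.

We also use the functions of Beurling and Selberg. For each $\eps>0$ there are integrable functions $\phi^-\le\mathbf 1_I\le\phi^+$ with $\int(\phi^+-\phi^-)<\eps$ whose Fourier transforms lie in $C_c(\RR)$.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Fix $\kappa$ as in Proposition \ref{prop:resonant}. If the theorem is false, there are $T_j\to\infty$ and $\xi_j\in T_j^2\mathcal K$ with
\[
\NT(T_j,\xi_j)=o\bigl(T_j^2/(\log\log T_j)^2\bigr).
\]
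By Proposition \ref{prop:resonant}, $T_j$ is not $\kappa$-resonant for large $j$. By (1), and since $\nu(0)>0$, we have $|\xi_j|\to\infty$.

Choose $w\in C_c^\infty(\Omega)$ with $0\le w\le1$ and $\nu_w>0$ on $\mathcal K$. Choose $\phi^-$ with $\int\phi^->0$. Then Proposition \ref{prop:smooth} gives
\[
\NT(T_j,\xi_j)\ge\sum_xw(x/T_j)\phi^-(Q(x)-\xi_j)\gg T_j^2,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dioph}]
Let $N$ be the exponent in the Diophantine condition, and fix $\kappa<1/2$ with $(N+1)\kappa<2$. In \eqref{eq:res} we have $k\ll T^\kappa$, and $k\to\infty$ with $T$. So no large $T$ is $\kappa$-resonant. This conclusion is not affected by the rescaling of $Q$ in Section 2.

Choose nonnegative functions $w^\pm_l\in C_c^\infty(\RR^4)$ with $w_l^-\uparrow\mathbf 1_\Omega$ and $w_l^+\downarrow\mathbf 1_{\overline\Omega}$. By the assumption on $\partial\Omega$, the continuous functions $\nu_{w_l^+}-\nu_{w_l^-}$ decrease pointwise to $0$. By Dini's theorem they converge uniformly. Hence $\nu_{w_l^\pm}\to\nu$ uniformly, and $\nu$ is continuous.

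It suffices to prove the estimate along sequences $(T_j,\xi_j)$ with $T_j\to\infty$ in which $\xi_j$ is bounded or $|\xi_j|\to\infty$. The first case follows from (2) and (3). In the second case $\NT^*=\NT$ for large $j$, and
\[
w_l^-(y)\phi^-(u)\le\mathbf 1_\Omega(y)\mathbf 1_I(u)\le w_l^+(y)\phi^+(u).
\]
Apply Proposition \ref{prop:smooth} to both sides. Then let $l\to\infty$ and $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
The form $Q(x,y)=B(x)-B(y)$ is Diophantine, since its restriction to $y=0$ is. Apply Theorem \ref{thm:dioph} with $T^2=R$ and $\Omega=\{B(x)<1,\ B(y)<1\}$. The boundary of $\Omega$ meets each level set in a set of dimension at most $2$. The form $B$ pushes area forward to $c_B$ times Lebesgue measure on $(0,\infty)$. Hence $\nu(u)=c_B^2\max(1-|u|,0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fail}]
Let $\mathcal U_j$ be the set of forms of the given signature for which $\NT(T,\xi)>jT^2$ for some $T>j$ and $\xi>j$. It is open, because $\Omega$ and $I$ are open. By Baire's theorem, it suffices to show that $\mathcal U_j$ contains each form $Q=F/k$ of this signature with $F$ primitive integral and $k>0$.

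Choose $y_0\in\Omega$ with $F(y_0)>0$, and $W\in C_c^\infty(\Omega)$ with $0\le W\le1$ and $W(y_0)=1$. Let $p_1,\dots,p_r$ be the first $r$ odd primes with $(\frac D{p_i})=1$. The function $\varrho$ has period $8|D|$, is supported on reduced residues, and is not identically zero. By Dirichlet's theorem there are arbitrarily large primes $\ell$ such that $n=p_1\cdots p_r\ell$ has $\varrho(n)>0$. By the proof of Lemma \ref{lem:series}, and in particular by \eqref{eq:split},
\[
\fS(n)\gg_F\prod_{i\le r}\bigl(1+p_i^{-1}-p_i^{-2}-p_i^{-3}\bigr).
\]
The right side tends to infinity with $r$.

Put $T=(n/F(y_0))^{1/2}$, and choose $\xi$ with $n/k\in\xi+I$. Then $\fJ(W,n)$ is a positive constant independent of $n$. Take $r$ large, and then $\ell$ large. Proposition \ref{prop:kloo} gives $\NT(T,\xi)>jT^2$, as required.
\end{proof}

\end{document}
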